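\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremintro}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
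\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Von Neumann Equivalence of Higher Rank Lattices]{Boundary Realizations and\\ von Neumann Equivalence of Higher Rank Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a countable group which is von Neumann equivalent to a lattice in a simple Lie group $G$ of real rank at least two is, up to a finite kernel, a lattice in $\Aut(G)$. More precisely, every von Neumann coupling of the two groups contains a commutative one. We deduce this from a monotony theorem for realizations on the Furstenberg boundary of $G$.
\end{abstract}

\maketitle

\section{Introduction}

Iozzi, Kuhn and Steger showed in \cite{IKS} that every tempered representation of a torsion free non-elementary hyperbolic group has a \emph{boundary realization}. Such a realization amounts to an equivariant unital positive map from the continuous functions on the boundary to the operators on the representation space. It is \emph{perfect} if this map is multiplicative. Following \cite{KS}, they ask how many realizations there are and which of them are perfect, and they speak of \emph{monotony} when there is exactly one and it is perfect. For free groups, Hebisch, Kuhn and Steger \cite{HKS} found that a \emph{finite trace condition} on one pair of realizations determines all the others.

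These notions make sense for a group acting on any von Neumann algebra. If the algebra is commutative, a realization is a boundary map with values in probability measures, and it is perfect if these are point masses. Proving that they are is a basic step in the superrigidity theorems of Margulis and Zimmer. In this paper we carry out that step, and the ones which follow it, for lattices of higher rank acting on noncommutative algebras.

\medskip
Following Ishan, Peterson and Ruth \cite{IPR}, two countable groups are \emph{von Neumann equivalent} if they have commuting trace preserving actions on a semifinite von Neumann algebra $\mcP$, each with a fundamental domain of finite trace. The algebra $\mcP$ is called a \emph{coupling} (see \S~\ref{sec:couplings}). Commutative couplings define Gromov's measure equivalence, while an isomorphism $L(\Gamma)\cong L(\Lambda)$ of group von Neumann algebras gives the coupling $B(\ell^2\Gamma)$.

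Throughout the paper $G$ is a connected simple real Lie group with trivial center and real rank $r\geq2$, and $\Gamma$ is a lattice in $G$.

\begin{theoremintro}\label{thm:main}
Let $\mcP$ be a coupling of $\Gamma$ with a countable group $\Lambda$.
\begin{enumerate}
\item $\mcP$ contains a $\Gamma\times\Lambda$-invariant abelian von Neumann subalgebra on which the trace is semifinite.
\item $\Lambda$ is measure equivalent to $\Gamma$. Hence there is a homomorphism $\Lambda\to\Aut(G)$ with finite kernel whose image is a lattice.
\end{enumerate}
\end{theoremintro}

Two kinds of couplings have been understood before. For commutative $\mcP$ the last assertion is Furman's theorem \cite{Fur}, which we use in the final line of the proof. The other extreme, where $\mcP$ is a factor of type I, contains Connes' rigidity problem for lattices (see \cite{Hou,HI}). That problem is solved in the recent preprints \cite{OAIa,OAIb}, which describe the bifinite correspondences between twisted group factors for a class of lattices larger than ours. We do not use those preprints. Theorem~\ref{thm:main} covers couplings of every type, with no integrability assumption and no restriction on the root system of $G$.

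\medskip
As in \cite{Fur} (see also \cite{BFS}), the main case is a coupling of $\Gamma$ with itself. By induction it gives an algebra $\mcM$ with an action of $G\times H$, where $H$ is a second copy of $G$. Let $P$ be a minimal parabolic subgroup. A \emph{realization} is an $H$-equivariant unital positive map $C(H/P)\to\mcM$, and $G$ permutes the realizations.

\begin{theoremintro}\label{thm:monotony}
For every coupling of $\Gamma$ with itself, exactly one realization is fixed by the subgroup $P$ of $G$. This realization is perfect, and the ranges of all its $G$-translates commute with each other.
\end{theoremintro}

Theorem~\ref{thm:main} has the following consequences.

\begin{theoremintro}\label{thm:cor}
\begin{enumerate}
\item A lattice in a connected simple Lie group $G'$ with trivial center is von Neumann equivalent to $\Gamma$ if and only if $G'\cong G$.
\item Let $\Gamma$ and $\Lambda$ act on tracial von Neumann algebras $\mcB_1$ and $\mcB_2$, preserving the traces. If a trace preserving isomorphism $\mcB_1\rtimes\Gamma\to\mcB_2\rtimes\Lambda$ carries $\mcB_1$ onto $\mcB_2$, then $\Lambda$ is, up to a finite kernel, a lattice in $\Aut(G)$.
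\end{enumerate}
\end{theoremintro}

Several ideas in the proof come from earlier work. Proposition~\ref{prop:hopf} is a higher rank form of the principle of \cite{HKS}, proved by a variant of Hopf's argument. Matching the walls of two buildings through a boundary map goes back to Mostow and is developed in \cite{BF}. Boundaries that are small at infinity, and normal parts of biduals, are used as in \cite{BIP,IPR}. The estimate in the appendix follows Ricci and Stein \cite{RS}.

\bigskip
After the preliminaries of \S~\ref{sec:prelim}, we reduce in \S~\ref{sec:growth} to ergodic couplings and show that they distort distances at most linearly. In \S~\ref{sec:ftc} this yields a realization satisfying a finite trace condition. In \S~\ref{sec:monotony} we prove that it is unique and perfect, and in \S~\ref{sec:commute} that its translates commute. The three theorems are deduced in \S~\ref{sec:rigidity}. Appendix~\ref{app} contains the proof of a lemma used in \S~\ref{sec:growth}.

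\section{Preliminaries}\label{sec:prelim}

\subsection{Flag Manifolds}
Fix an Iwasawa decomposition $G=KAN$. Let $P=MAN$ and $\bar P=MA\bar N$ be the corresponding opposite minimal parabolic subgroups, $\Pi$ the set of simple roots, and $2\varrho$ the sum of the positive roots with multiplicities. We regard roots as additive characters of $MA$. The Cartan decomposition is written $h=k_1e^{\kappa(h)}k_2$, and $|h|:=\|\kappa(h)\|$. Recall that $\|\kappa(h_1hh_2)-\kappa(h)\|\leq|h_1|+|h_2|$.

For $I\subseteq\Pi$ let $A_I\leq A$ be the common kernel of the roots in $\Pi\setminus I$, so that $\dim A_I=|I|$. Let $P_I=Z_G(A_I)N_I$ be the corresponding standard parabolic subgroup and $\bar P_I$ the opposite one. The same letters denote the subgroups of the second copy $H$ of $G$, and $\Gamma'<H$ is the copy of $\Gamma$. Haar measure is normalized so that $\Gamma$ has covolume one. Put
\[
Y_I:=H/P_I,\qquad Y_I^*:=H/\bar P_I,\qquad Y:=Y_\Pi\cong Y_\Pi^* .
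\]
Two sets $U\subseteq Y_I$ and $V\subseteq Y_I^*$ are \emph{opposite} if $U\times V$ lies in the open $H$-orbit.

The points of $Y$, and those of $G/P$, are the chambers of a spherical building. The $H$-orbits in $Y\times Y$ are the relative positions $w$ in the Weyl group, and the longest element $w_0$ corresponds to opposite chambers. An \emph{$\alpha$-panel} is a fiber of $Y\to Y_{\Pi\setminus\{\alpha\}}$. If $(y,y')$ has position $w$ and $\ell(ws_\alpha)>\ell(w)$, then $(y,y'')$ has position $ws_\alpha$ for every other chamber $y''$ of the $\alpha$-panel of $y'$. Every panel contains a chamber not opposite to a given one. A minimal gallery is determined by its ends and its type.

We use the following standard facts; see \cite{Zim} for the first two.
\begin{enumerate}
\item[(F1)] (Howe--Moore.) In a unitary representation of $G$, a vector fixed by a closed noncompact subgroup is fixed by $G$.
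\item[(F2)] $\Gamma'$ has property (T), and it preserves no probability measure on $Y_I$ if $I\neq\emptyset$. Hence it preserves none on the visual boundary of $H/K$.
\item[(F3)] Let $L\leq G$ be connected, semisimple and noncompact. Then $L$ has a finite subset which admits no almost invariant vectors in any unitary representation of $G$ without fixed vectors. Indeed, by \cite{Cow} a tensor power of such a representation is tempered, and $L$ contains a discrete nonabelian free group.
\item[(F4)] (Imprimitivity, \cite[Chapter X, \S4]{Tak}.) Let a locally compact group $S$ act on a von Neumann algebra $\mcC$, and let $L^\infty(S/Q)$ be equivariantly embedded in its center. Then $\mcC$ is induced from an action of $Q$. The same holds for invariant subalgebras containing $L^\infty(S/Q)$ and for equivariant $L^\infty(S/Q)$-linear normal positive maps.
\end{enumerate}

\subsection{Couplings}\label{sec:couplings}
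Let a unimodular group $B$ act on a von Neumann algebra $\mcP$, preserving a normal faithful semifinite trace $\Tr$. For positive $x,y$ we write $\Tr(xy)$ for $\Tr(x^{1/2}yx^{1/2})$. A \emph{partition of unity} is an element $x\geq0$ with $\int_Bb(x)\,db=1$. The normal weight $\Tr_B(y):=\Tr(xy)$ then satisfies
\begin{equation}\label{eq:trB}
\int_B\Tr_B\big(b(y)\big)\,db=\Tr(y)\qquad(y\geq0).
\end{equation}
Applying \eqref{eq:trB} to $z^*x'z$, where $z\in\mcP^B$ and $x'$ is another partition of unity, gives $\Tr(x\,z^*z)=\Tr(x'zz^*)$. So $\Tr_B$ restricts to a trace on the fixed algebra $\mcP^B$ which does not depend on $x$. This trace is faithful and semifinite.

\begin{definition}
A \emph{coupling} of two countable groups is an algebra $(\mcP,\Tr)$ with commuting trace preserving actions of the two groups, each of which has a partition of unity of finite trace. It is \emph{ergodic} if only the scalars are fixed by both groups.
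\end{definition}

In \cite{IPR} the partitions of unity are required to be projections; we do not need this. Passing to the algebra generated by their translates, we may and do assume that $\mcP$ has separable predual.

Until \S~\ref{sec:rigidity} we fix a coupling $\mcM_0$ of $\Gamma$ with $\Gamma'$. Let $x_0$ be a partition of unity for $\Gamma'$, and scale the trace so that $\Tr(x_0)=1$. Let $\mcM$ be the algebra of bounded measurable functions $x:G\times H\to\mcM_0$ with $x(g\gamma,h\delta)=(\gamma,\delta)^{-1}x(g,h)$. The group $G\times H$ acts on $\mcM$ by left translation and preserves the trace obtained by integrating over $G/\Gamma\times H/\Gamma'$. Fix a Borel fundamental domain $D$ for $G/\Gamma$. The formula
\[
X(f)(d,h):=\sum_{\delta\in\Gamma'}f(h\delta)\,\delta(x_0)\qquad(d\in D,\ h\in H)
\]
defines an $H$-equivariant normal unital positive map $X:L^\infty(H)\to\mcM$ with $\Tr X(f)=\int f$. In the same way we get a $G$-equivariant map $X':L^\infty(G)\to\mcM$.

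The fixed algebras $\mcM^H$ and $\mcM^G$ carry finite traces, invariant under $G$ and $H$ respectively. For a closed subgroup $B\leq A$, the element $X'(\chi)$ is a partition of unity whenever $\chi\geq0$ is bounded and $\int_B\chi(bg)\,db=1$. So $\mcM^B$ has an $H$-invariant trace $\Tr_B$. If $\mcM_0$ is ergodic, then (F1) applied to $L^2(\mcM^H)$ gives
\begin{equation}\label{eq:HM}
\mcM^{B\times H}=\CC\qquad\text{for every closed noncompact }B\leq G .
\end{equation}

\begin{lemma}\label{lem:infinite}
Let $y\in\mcM^A$ be positive and fixed by a nontrivial connected subgroup $N'\leq N$ normalized by $A$. If $\Tr_A(y)<\infty$, then $y=0$.
\end{lemma}

\begin{proof}
Write $G=N'A\Sigma$ with $\Sigma$ a Borel cross section, and take $\chi(nas)=\chi_0(a)$ with $\int\chi_0=1$. Then $C\mapsto\Tr\big(yX'(\chi\one_{CA\Sigma})\big)$ is an invariant measure on the noncompact group $N'$, of total mass $\Tr_A(y)$.
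\end{proof}

\subsection{Boundary Realizations}

\begin{definition}
A \emph{realization} on a flag manifold $Y'$ of $H$ is an $H$-equivariant unital positive map $\Phi:C(Y')\to\mcM$. It is \emph{perfect} if it is multiplicative. When $Y'$ is not mentioned, it is $Y$.
\end{definition}

We also view $\Phi$ as an operator valued measure. It vanishes on Lebesgue null sets $E$, because $h\mapsto\Phi(hE)$ is weakly continuous and vanishes almost everywhere by Fubini's theorem. Let $m$ be the $K$-invariant probability measure on $Y$ and put $\hat f(h):=\int f(hy)\,dm(y)$. Then $f\mapsto X(\hat f)$ is a realization. The realizations form a compact convex $G$-space, so every amenable subgroup of $G$ fixes one.

\begin{lemma}\label{lem:density}
Let $\Psi$ be a realization on a flag manifold.
\begin{enumerate}
\item If $V$ is a nonempty open set, the supremum of the support projections of the elements $g\Psi(V)$, $g\in G$, is $1$.
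\item Suppose that $\Psi$ is a $\bar P$-invariant realization on $Y_I^*$. Let $\Phi:C(Y_I)\to\mcM^P$ be positive and equivariant. If $\Phi(U)\Psi(V)=0$ for all compact opposite sets $U,V$, then $\Phi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The supremum $q(V)$ lies in $\mcM^G$, and $h(q(V))\geq\Psi(hV)$. Choose $h_n$ so that the sets $h_nV$ exhaust an open Bruhat cell. Then $h_n(q(V))\to1$. Since $H$ preserves a faithful finite trace on $\mcM^G$, we get $q(V)=1$.

(2) We have $\Phi(U)\,g\Psi(V)=0$ for $g$ in the dense set $P\bar P$, hence for all $g$. By (1), $\Phi$ vanishes on all small sets.
\end{proof}

We shall use Stinespring dilations in the following form. Let $\Psi$ take values in an $H$-invariant algebra $\mcB$ with an invariant semifinite trace. Let $\mcN$ be the commutant of the right action of $\mcB$ on the Hilbert space $C(Y)\otimes_\Psi L^2(\mcB)$. It contains a representation $\sigma$ of $C(Y)$ and the projection $\mathsf e$ onto $1\otimes L^2(\mcB)$, with $\mathsf e\mcN\mathsf e=\mcB$ and $\mathsf e\sigma(f)\mathsf e=\Psi(f)$. The action of $H$ and the invariant trace extend to $\mcN$. By Arveson's Radon--Nikodym theorem, the equivariant maps $0\leq\Psi'\leq\Psi$ with values in $\mcB$ are exactly the maps $f\mapsto\mathsf ez\sigma(f)\mathsf e$ with $0\leq z\leq1$ in $\mcN^H\cap\sigma(C(Y))'$, and $z$ is unique.

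\begin{lemma}\label{lem:mautner}
Let $\Psi$ be a $P$-invariant realization and let $0\leq\Psi'\leq\Psi$ be equivariant and $MA$-invariant. Then $\Psi'$ is $P$-invariant. The same holds for $\bar P$.
\end{lemma}

\begin{proof}
Take $\mcB=\mcM$. The group $P$ acts continuously on $\mcN^H\cap\sigma(C(Y))'$ and preserves the faithful normal state $z\mapsto\Tr_H(\mathsf ez\mathsf e)$. By Mautner's lemma an $A$-fixed element is $N$-fixed.
\end{proof}

For realizations $\Phi,\Psi$ and $t\in\CC^n\otimes\mcM$, the \emph{support} of $\Phi\,t\,\Psi$ is the complement in $Y\times Y$ of the union of the open sets $U\times V$ such that $\Phi(U)t\Psi(V)=0$. By positivity and a partition of unity, $\Phi(f)t\Psi(f')=0$ whenever $\supp f\times\supp f'$ misses the support.

\section{Linear Growth}\label{sec:growth}

\subsection{Reduction to Ergodic Couplings}
We realize $\mcR:=\mcM_0\rtimes\Gamma'$ as the algebra of bounded matrices $(z_{\delta,\epsilon})_{\delta,\epsilon\in\Gamma'}$ over $\mcM_0$ with $z_{s\delta,s\epsilon}=s(z_{\delta,\epsilon})$ for $s\in\Gamma'$. Its trace is $\tr z=\Tr z_{e,e}$, and $\Gamma$ acts entrywise. Let $z^{(\delta)}$ be the part of $z$ with entries in the positions $(\epsilon,\epsilon\delta)$. The \emph{support} of $z$ is $\{\delta:z^{(\delta)}\neq0\}$. We write $z^{\leq R}$ and $z^{>R}$ for the sums of the $z^{(\delta)}$ over $|\delta|\leq R$ and $|\delta|>R$. By Kaplansky's theorem, a contraction in $L^2(\mcR)$ is an $L^2$-limit of finitely supported contractions, which we call its \emph{approximants}.

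The column $v:=(\delta(x_0^{1/2}))_\delta$ is an isometry. The projection $p:=vv^*\in\mcR$ has trace one, and $p\mcR p=v\mcM_0^{\Gamma'}v^*$. Put $c_\gamma:=v\,\gamma(v)^*\in\mcR$.

\begin{lemma}\label{lem:tight}
Let $(\eta_i)$ be unit vectors in $L^2(\mcR)\otimes\ell^2$, and take limits along an ultrafilter. Assume that
\begin{enumerate}
\item[(a)] $\lim_i\langle z\eta_i,\eta_i\rangle=\tr(zp)$ for every finitely supported $z\in\mcR$;
\item[(b)] $\lim_k\lim_i\|c^k_\gamma\,\gamma(\eta_i)\,c_\gamma^{k*}-\eta_i\|=0$ for every $\gamma\in\Gamma$, where $c_\gamma^k\to c_\gamma$ are approximants.
\end{enumerate}
Then $\lim_{R\to\infty}\lim_i\|\eta_i^{>R}\|=0$.
\end{lemma}

\begin{proof}
For $f\in\ell^\infty(\Gamma')$ let $m_f$ be the diagonal matrix with entries $f(\delta)$. Consider $\lim_i\Tr(b\,\eta_im_f\eta_i^*)$, where $b$ is a matrix with finitely many nonzero entries, $\Tr$ is the full matrix trace, and we sum over the $\ell^2$ index. For $f=1$ it equals $\Tr(bp)$ by (a). Hence in general it equals $\Tr(b\,v\Theta(f)v^*)$, for a $\Gamma'$-equivariant unital positive map $\Theta:\ell^\infty(\Gamma')\to\mcM_0$. In particular
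\[
\Tr\big(x_0\Theta(f)\big)=\lim_i\sum_\delta f(\delta)\|\eta_i^{(\delta)}\|^2 .
\]
Let $f\geq0$ be continuous on the visual compactification of $H/K$. Put $f_R(\delta):=f(\delta K)\psi(|\delta|/R)$, where $\psi$ is $0$ on $[0,1]$, $1$ on $[2,\infty)$ and affine in between. Then $\|[m_{f_R},c_\gamma^k]\|\to0$ as $R\to\infty$. By (b) we also have $\gamma(\eta_i)c_\gamma^{k*}c_\gamma^k\approx\gamma(\eta_i)$, and therefore
\[
\Tr(b\,\eta_im_{f_R}\eta_i^*)\approx\Tr\big(c_\gamma^{k*}b\,c_\gamma^k\;\gamma(\eta_im_{f_R}\eta_i^*)\big).
\]
The errors vanish when we take the limits in $i$, $R$ and $k$, in this order. Thus $\Theta_\infty(f):=\lim_R\Theta(f_R)$ is fixed by $\Gamma$. Now $\Tr_\Gamma\circ\,\Theta_\infty$ is a finite $\Gamma'$-invariant measure on the visual boundary. It vanishes by (F2), so $\Theta_\infty(1)=0$.
\end{proof}

\begin{corollary}\label{cor:reduction}
Let $\mcF:=\mcM_0^{\Gamma\times\Gamma'}$. Then $\mcF'\cap\mcM_0$, with the restricted trace, is a coupling, and it is a direct integral of ergodic couplings.
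\end{corollary}

\begin{proof}
Lemma~\ref{lem:tight} applies to $\eta_i=vu_iv^*$, for any unitaries $u_i\in\mcF$. So $\sum_{|\delta|\leq R}\Tr(u^*x_0u\,\delta(x_0))\to1$, uniformly over the unitaries $u\in\mcF$. Let $\bar x$ be the element of least norm in the $L^2$-closed convex hull of the $u^*x_0u$. It commutes with $\mcF$, and it satisfies $\sum_\delta\delta(\bar x)\leq1$ and $\Tr\bar x\geq1$. By \eqref{eq:trB} it is a partition of unity for $\Gamma'$. By symmetry there is one for $\Gamma$. Finally, the fixed algebra of $\mcF'\cap\mcM_0$ is central, and we decompose over it.
\end{proof}

\emph{From here to the end of \S~\ref{sec:commute} we assume that $\mcM_0$ is ergodic.}

\subsection{The Distortion of a Coupling}
Let $\mcQ:=\Ind_\Gamma^G\mcR$, which we identify with $L^\infty(D)\ovt\mcR$. Supports and approximants are defined as before, and $G$ preserves supports. We regard $v$ and $p$ as constant functions on $D$, and put $u_g:=v\,g(v)^*\in\mcQ$. Then $u_{gg'}=u_g\,g(u_{g'})$, the map $g\mapsto u_g$ is $L^2$-continuous, and
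\begin{equation}\label{eq:cocycle}
u_g(d)=c_\gamma,\quad g(z)(d)=\gamma\big(z(d')\big)\qquad\text{if }g^{-1}d=d'\gamma^{-1}\text{ with }d,d'\in D .
\end{equation}
The probability measure $\mu_g(\delta):=\|u_g^{(\delta)}\|_2^2$ on $\Gamma'$ satisfies
\begin{equation}\label{eq:mu}
\Tr\big(X(\chi)\;gX(f)\big)=\sum_\delta\mu_g(\delta)\int_H\chi(h)f(h\delta)\,dh .
\end{equation}
For a commutative coupling with a fundamental domain, $\mu_g$ is the distribution of the associated cocycle at $g$.

Fix $\alpha\in\Pi$. Let $L$ be the semisimple group generated by the $\exp\mathfrak g_{\pm\beta}$ with $\beta\in\Pi\setminus\{\alpha\}$. It commutes with $A_{\{\alpha\}}$. The next lemma is a form of (F1) for approximate representations of $\Gamma$. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:robust}
There is a countable subgroup $L_0<L$ with the following property. Let $h_n$ be measurable maps from $G$ to the unit sphere of a Hilbert space, and let $\sigma_{n,\gamma}$ be linear contractions of that space. Suppose that
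\[
h_n(\,\cdot\,\gamma^{-1})-\sigma_{n,\gamma}h_n\to0\qquad\text{and}\qquad h_n(l\,\cdot\,)-h_n\to0
\]
locally in measure, for all $\gamma\in\Gamma$ and $l\in L_0$. Then, along a subsequence, $h_n(g)-h_n(g')\to0$ locally in measure on $G\times G$.
\end{lemma}

For $a\in A_{\{\alpha\}}$ let $E_az:=\tr(zu_a^*)u_a$ be the orthogonal projection of $L^2(\mcQ)$ onto $\CC u_a$.

\begin{proposition}\label{prop:local}
For every $\varepsilon>0$ there are $R>0$ and operators $T_a$, $a\in A_{\{\alpha\}}$, which are contractions on $\mcQ$ and on $L^2(\mcQ)$, increase the radius of supports by at most $R$, and satisfy $\|T_a-E_a\|_{L^2\to L^2}\leq\varepsilon$.
\end{proposition}

\begin{proof}
Let $\mathcal T\subseteq\prod_aB(L^2\mcQ)$ be the convex hull of the families $z\mapsto q\,l(z)\,a(q)^*$, where $l\in L$ and $q\in\mcQ$ is a finitely supported contraction. By the Hahn--Banach theorem it suffices to show that $E=(E_a)$ lies in the weak closure of $\mathcal T$. Every bounded functional on the product is a coefficient of its representation on an ultrapower $\mcH$ of $\bigoplus_aL^2(\mcQ)\otimes\ell^2$. So we fix such an $\mcH$ and show that $E$ lies in the strong closure of $\mathcal T$ on $\mcH$. A vector of $\mcH$ is a family $z=(z_i)$, where $z_i$ has countably many components in $L^2(\mcQ)$, each labelled by some $a$. All operations below are taken componentwise.

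Let $\mcA$ be the norm closure of the finitely supported elements of $\mcQ$. It acts on $\mcH$ by $z\mapsto qz$ and by $z\mapsto z\,a(q)$. Let $\mcH_0$ be the largest subspace on which both actions extend to normal actions of $\mcQ$, and denote the extensions by dots. A priori they differ from componentwise multiplication by elements of $\mcQ$. The formula
\[
\pi(l)z:=u_l\cdot l(z)\cdot u_l^*
\]
defines a unitary representation of the discrete group $L$ on $p\cdot\mcH_0\cdot p$. Extend $\pi(l)$ by zero. By Kaplansky's theorem in $\mcA^{**}$, each $\pi(l)$ lies in the strong closure of $\mathcal T$. By the mean ergodic theorem, so does the projection onto the $\pi(L)$-fixed vectors. The range of $E$ consists of fixed vectors, because $u_l\,l(u_a)=u_a\,a(u_l)$. It remains to show that every fixed unit vector $z$ lies in that range.

\emph{Step 1: the modulus of $z$ is constant on $D$.} Put $h_i:=(z_iz_i^*)^{1/2}$. The left and the right state of $h=(h_i)$ on $\mcA$ both equal the left state of $z$, so they are normal. Let $q$ be an approximant of $u_l$. The map $z\mapsto q\,l(z)a(q)^*$ nearly fixes $z$, so both of its factors nearly preserve the norm. Hence $h_i^2$ is close to $(q\,l(h_i)q^*)^2$ in $L^1$. By the Powers--St\o rmer inequality,
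\begin{equation}\label{eq:hinv}
\lim_{q\to u_l}\lim_i\|q\,l(h_i)\,q^*-h_i\|=0\qquad(l\in L).
\end{equation}
Choose approximants $c_\gamma^k\to c_\gamma$, only finitely many of which are nonzero for each $k$, and put $\sigma^k_\gamma(\eta):=c^k_\gamma\gamma(\eta)c_\gamma^{k*}$. View $h_i$ as a map $D\to L^2(\mcR)\otimes\ell^2$. Write $\approx$ when a difference tends to $0$ in $L^2(D)$ as we take the limit first in $i$ and then in $k$. By normality,
\[
\sigma^k_\gamma\sigma^k_{\gamma'}h_i\approx\sigma^k_{\gamma\gamma'}h_i,\qquad\sigma^k_eh_i\approx h_i .
\]
By \eqref{eq:cocycle} and \eqref{eq:hinv}, $h_i(d)\approx\sigma_\gamma^kh_i(d')$ where $l^{-1}d=d'\gamma^{-1}$. In particular the functions $\|h_i(\cdot)\|$ are almost $L$-invariant in $L^2(G/\Gamma)$, so they tend to $1$ by (F3). Extend $h_i$ to $G$ by $d\gamma^{-1}\mapsto\sigma^k_\gamma h_i(d)$, and normalize the values. The countably many hypotheses of Lemma~\ref{lem:robust} hold along a suitable sequence of pairs $(i,k)$, which can be chosen with $i$ in any given set of the ultrafilter. We conclude that $\lim_i\|h_i-\eta_i\|=0$ for some self-adjoint unit vectors $\eta_i\in L^2(\mcR)\otimes\ell^2$, and that these satisfy (b) of Lemma~\ref{lem:tight}.

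\emph{Step 2: the modulus of $z$ is a multiple of $p$.} The normal state of $\mcR$ defined by $(\eta_i)$ is invariant under $y\mapsto c_\gamma\gamma(y)c_\gamma^*$. By ergodicity it is $\tr(\,\cdot\,p)$, so (a) holds as well. Put $q:=c_\gamma-c_\gamma^k$. Then
\[
\lim_i\|q\,\gamma(\eta_i^{\leq R})\|^2\leq\sum_{|\delta|\leq2R}\lim_i\|(q^*q)^{(\delta)}\gamma(\eta_i)\|\leq\sum_{|\delta|\leq2R}2\|q\|_2 .
\]
Together with Lemma~\ref{lem:tight}, this allows us to replace $c_\gamma^k$ by $c_\gamma$ in (b). So $\eta_i$ is asymptotic to $vy_iv^*$, where $y_i\in L^2(\mcM_0^{\Gamma'})\otimes\ell^2$ is almost $\Gamma$-invariant. By property (T) and ergodicity, $\eta_i$ is asymptotic to $p\otimes\lambda_i$ with $\lambda_i\in\ell^2$.

\emph{Step 3.} By the polar decomposition we may now assume that the operator norms of the components of $z_i$ are bounded in $\ell^2$. On such vectors the dotted actions are the componentwise ones. So $z_i$ is asymptotic to $u_l\,l(z_i)\,a(u_l)^*$ for every $l\in L$. This means that $z_i$ is asymptotic to $v\,y_i\,a(v)^*$, where $y_i\in L^2(\mcM^H)\otimes\ell^2$ is almost $L$-invariant. By (F3), $z$ lies in the range of $E$.
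\end{proof}

\begin{corollary}\label{cor:linear}
There is $C>0$ such that $\mu_a\{\delta:|\delta|\leq C(1+|a|)\}\geq\frac12$ for every $a$ in the closed positive chamber $A^+$.
\end{corollary}

\begin{proof}
Fix a small $\theta>0$ and an element $a\neq e$ of $A_{\{\alpha\}}\cap A^+$. By interpolation, $\|T_b-E_b\|_{L^{2r}\to L^{2r}}\leq2\varepsilon^{1/r}$, and we choose $\varepsilon$ so that this is at most $\theta/3$. Let $z_0$ and $q$ be approximants of $p$ and $u_a$, within $\theta$ in $L^{2r}$.

Suppose that $\|z_n-u_{a^n}\|_{2r}\leq\theta$. Then $z':=z_n\,a^n(q)$ is within $2\theta\leq\frac12$ of $u_{a^{n+1}}$. So $E_{a^{n+1}}z'=\lambda u_{a^{n+1}}$ with $|\lambda|\geq\frac12$, and $z_{n+1}:=\lambda^{-1}T_{a^{n+1}}z'$ is within $\theta$ of $u_{a^{n+1}}$. The support of $z_n$ has radius $O(n+1)$.

Do this for each of the $r$ simple roots. Every element of $A^+$ has the form $b\,a_1^{n_1}\cdots a_r^{n_r}$ with $b$ in a fixed compact set. The cocycle identity and H\"older's inequality then give an $L^2$-approximation of the corresponding cocycle value, with error $O(\theta)$ and with support of radius $O(1+\sum n_j)$.
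\end{proof}

\section{The Finite Trace Condition}\label{sec:ftc}

Fix a nonempty set $J\subseteq\Pi$. Let $F_T:=\{a\in A_J:T\leq\beta(a)\leq2T\text{ for }\beta\in J\}$. Let $\psi$ be $1$ on $[0,1]$, $0$ on $[2,\infty)$ and affine in between. For $f\in L^\infty(H)$ put
\[
\Theta(f):=\lim_T\frac1{\vol F_T}\int_{F_T}aX\big(\psi(|\cdot|/CT)\,f\big)\,da ,
\]
a weak limit along an ultrafilter as $T\to\infty$. By \eqref{eq:mu} and Corollary~\ref{cor:linear}, we can choose $C$ so that $\Theta\neq0$. The map $\Theta$ is positive and $H$-equivariant. Its values are fixed by $A_J$. They are also fixed by $N_J$, since $a^{-1}na\to e$ for $n\in N_J$, and hence $u_{a^{-1}na}\to p$ in $L^2$.

For $I\subseteq\Pi$ let $\Sigma^I_R:=\{h:\beta(\kappa(h))\leq R\text{ for all }\beta\notin I\}$. Choose a minimal $I$ such that $\Theta(\one_{\Sigma_R^I})\neq0$ for some $R$, and define
\[
\Theta_J(f):=\lim_{R\to\infty}\Theta(\one_{\Sigma^I_R}f).
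\]
This map is again $H$-equivariant. By \eqref{eq:HM}, $\Theta_J(1)$ is a positive scalar, and we rescale so that it is $1$. By the minimality of $I$,
\begin{equation}\label{eq:vanish}
\Theta_J(f)=0\quad\text{if }f(h)\to0\text{ as }\min_{\beta\in I}\beta(\kappa(h))\to\infty .
\end{equation}

\begin{proposition}\label{prop:ftc}
The realization $\Phi^J(f):=\Theta_J(\hat f)$ has the following properties.
\begin{enumerate}
\item Its restriction to $C(Y_I)$ is $P_J$-invariant.
\item $|I|\geq|J|$.
\item If $J=\Pi$, then $\Tr_A\big(\Phi^\Pi(U)\Psi(V)\big)<\infty$ for every $A$-invariant realization $\Psi$ and all compact opposite sets $U,V\subseteq Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f\in C(Y_I)$ and $\delta\in H$. As $\min_{\beta\in I}\beta(\kappa(h))\to\infty$, the contraction of $Y_I$ gives
\begin{equation}\label{eq:poisson}
\hat f(h\delta)-f(k_1P_I)\to0,\qquad\text{where }h=k_1e^{\kappa(h)}k_2 .
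\end{equation}

(1) Let $g$ centralize $A_J$. For bounded $F$ on $H$, let $m_F$ be the diagonal matrix with entries $F(h\delta)$. Then
\[
gX(F)-X(F)=v^*[u_g,m_F]u_g^*v .
\]
Apply $a\in A_J$ and then a normal state $\omega$. Replacing $u_g$ in the commutator by an approximant $q$ causes an error which is small uniformly in $a$ and in $\|F\|_\infty\leq1$. This follows from the Cauchy--Schwarz inequality, because $a$ preserves the finite trace of $\mcM^H$. Since $[q,m_F]=\sum_\delta m_{F(\cdot\,\delta)-F}\,q^{(\delta)}$, what remains is at most
\[
\sum_{\delta\in\supp q}\omega\big(aX(|F(\cdot\,\delta)-F|^2)\big)^{1/2}.
\]
Take $F(h)=\psi(|h|/CT)\,\psi\big(\max_{\beta\notin I}\beta(\kappa(h))/R\big)\hat f(h)$ and average over $a\in F_T$. By \eqref{eq:vanish} and \eqref{eq:poisson}, the bound tends to $0$ as $T\to\infty$ and then $R\to\infty$. So $g$ fixes $\Theta_J(\hat f)$.

(2) and (3). Let $\Psi$ be an $A_J$-invariant realization on $Y_I^*$, and let $U\subseteq Y_I$ and $V\subseteq Y^*_I$ be compact and opposite. Put
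\[
\Omega:=\{h=k_1bk_2\in\Sigma_R^I:\ |h|\leq2CT,\ k_1P_I\in U\}.
\]
The expression $\Tr(X(\cdot)\Psi(\cdot))$ defines an $H$-invariant measure on $H\times Y_I^*$ whose first marginal is Haar measure. Hence
\[
\Tr\big(X(\one_\Omega)\Psi(V)\big)\leq\sup_y\vol\{h\in\Omega:hy\in V\}.
\]
The sets $k_1^{-1}V$ with $k_1P_I\in U$ lie in a fixed compact subset $V'$ of the open $N_I$-orbit in $Y_I^*$. The condition $hy\in V$ forces $k_2y\in b^{-1}V'$. This set has measure $O(e^{-2\varrho_I(b)})$, where $2\varrho_I$ is the sum of the roots in $N_I$. The Haar density in Cartan coordinates is $O(e^{2\varrho(b)})$, and $\varrho-\varrho_I$ is bounded on $\Sigma^I_R$. So the volume is $O_R(T^{|I|})$.

Now let $0\leq f\leq\one_U$ be continuous. By \eqref{eq:vanish}, \eqref{eq:poisson}, \eqref{eq:trB} and the lower semicontinuity of normal weights,
\[
\Tr_{A_J}\big(\Theta(\one_{\Sigma_R^I}\hat f)\,\Psi(V)\big)\leq\limsup_TO_R\big(T^{|I|-|J|}\big).
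\]
If $|I|<|J|$, this gives $\Phi^J(f)\Psi(V)=0$. For a $\bar P$-invariant $\Psi$ that contradicts Lemma~\ref{lem:density}(2), which proves (2). If $J=\Pi$, then $I=\Pi$ and $\Sigma_R^I=H$, and we obtain (3).
\end{proof}

\section{Monotony}\label{sec:monotony}

\subsection{Uniqueness}
Let $H$ act on a semifinite algebra $(\mcN,\tr)$, preserving the trace, and let $\sigma:C(Y)\to\mcN$ be an equivariant unital $*$-homomorphism. If $\Phi:C(Y)\to\mcN$ is positive and equivariant, then $\tr(\sigma(\cdot)\Phi(\cdot))$ is an invariant measure on the open orbit of $Y\times Y$. So on open rectangles it is $c(\Phi)$ times the invariant volume, for some $c(\Phi)\in[0,\infty]$.

\begin{proposition}\label{prop:hopf}
Assume that $\mcN^H\cap\sigma(C(Y))'=\CC$ and that $0<c(\Phi_0)<\infty$ for some $\Phi_0$. Then $c(\Phi)<\infty$ for every $\Phi$, and for all compact opposite sets $U,V$
\[
\sigma(V)\Phi(U)\sigma(V)=\frac{c(\Phi)}{c(\Phi_0)}\,\sigma(V)\Phi_0(U)\sigma(V).
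\]
\end{proposition}

\begin{proof}
Let $y_+,y_-\in Y$ be the points fixed by $P$ and $\bar P$. For $\chi\in C_c(H)$ put $\chi*x:=\int\chi(h)h(x)\,dh$ and $\check\chi(h):=\chi(h^{-1})$. Put also $\chi^+(hy_+):=\int_P\chi(hq)\,dq$, with left Haar measure, and define $\chi^-$ in the same way from $\bar P$ and $y_-$. Let $\varphi$ be bounded with compact support in the open cell $\bar Ny_+$. Writing Haar measure in the coordinates $\bar NP$, we find that
\begin{equation}\label{eq:approxid}
e^{2\varrho(b)}\,\chi*b(\varphi)\longrightarrow\Big(\int_{\bar N}\varphi\Big)\chi^+
\end{equation}
uniformly, as $b\in MA$ tends to infinity with $\min_{\beta\in\Pi}\beta(b)\to\infty$. The supports eventually lie in any neighborhood of $(\supp\chi)y_+$. The analogous statement holds for $b^{-1}$ and $y_-$.

Let $f\in C(Y)$ be nonnegative, with support opposite to $V$. Write $f=(\check\chi_1)^-$, where $\chi_1\geq0$ and $(\supp\chi_1)V\subseteq\bar Ny_+$. Choose nonzero functions $\chi_2\geq0$ and $f_0\geq0$ supported near $e\in H$ and near $y_-$. For positive $x\in\sigma(V)\mcN\sigma(V)$ put
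\[
x_b:=e^{2\varrho(b)}\,\chi_2*b(\chi_1*x),\qquad f_b:=e^{2\varrho(b)}\,\check\chi_1*b^{-1}(\check\chi_2*f_0).
\]
The invariance of the trace gives
\begin{equation}\label{eq:transport}
\tr\big(x_b\,\Phi(f_0)\big)=\tr\big(x\,\Phi(f_b)\big),
\end{equation}
and $f_b\to c_1f$ uniformly, with $c_1>0$.

Let $\mathbb E_b$ denote the average over $b\in MF_T$, for $J=\Pi$, followed by a weak ultralimit in $T$. For $\chi\in C_c(H)$ put
\[
\Xi(\chi):=\mathbb E_b\,e^{2\varrho(b)}\,\chi*b(\chi_1*x).
\]
This map is $H$-equivariant. By \eqref{eq:approxid}, $0\leq\Xi(\chi)\leq C\sigma(\chi^+)$ for $\chi\geq0$. Under right translation of $\chi$ by $P$, the element $\Xi(\chi)$ is multiplied by the same character as $\chi^+$. For $MA$ this holds because we average over F\o lner sets. For $n\in N$ it follows from \eqref{eq:approxid}, because $b^{-1}nb\to e$ and $\chi_1*x$ has a norm continuous orbit. Therefore $\Xi(\chi)$ depends only on $\chi^+$, and it defines an equivariant positive map on $C(Y)$ dominated by $C\sigma$. By our assumption this map is a scalar multiple of $\sigma$. Thus
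\begin{equation}\label{eq:mean}
\mathbb E_b\,x_b=\lambda(x)\,\sigma(\chi_2^+)
\end{equation}
for a positive linear functional $\lambda$, which does not depend on $\Phi$.

If $\tr x<\infty$, then \eqref{eq:transport}, \eqref{eq:mean} and lower semicontinuity give
\begin{equation}\label{eq:hopf}
\tr\big(x\,\Phi(f)\big)\geq c_2\,c(\Phi)\,\lambda(x),
\end{equation}
where $c_2>0$ depends only on $\chi_2$ and $f_0$. If $c(\Phi)<\infty$, we can pass to the limit on both sides of \eqref{eq:transport}, and \eqref{eq:hopf} is an equality for every $x$. Taking $\Phi=\Phi_0$, $f\neq0$ and $V$ with nonempty interior, we see that $\lambda$ is normal and nonzero. So $\lambda(x)>0$ for some $x$ of finite trace, and \eqref{eq:hopf} shows that $c(\Phi)<\infty$ for every $\Phi$. The equality in \eqref{eq:hopf} now gives the formula.
\end{proof}

\begin{theorem}\label{thm:unique}
The realization $\Phi^\Pi$ is the only $P$-invariant one.
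\end{theorem}

\begin{proof}
Let $\mcB:=\mcM^{MA}$, with the trace $\Tr_A$. Let $\Psi$ be an extreme point of the $\bar P$-invariant realizations, and let $(\mcN,\sigma,\mathsf e)$ be its dilation over $\mcB$. By Lemma~\ref{lem:mautner}, \eqref{eq:HM} and extremality, $\mcN^H\cap\sigma(C(Y))'=\CC$. We regard $P$-invariant realizations as maps into $\mathsf e\mcN\mathsf e$. Each of them has $c>0$ by Lemma~\ref{lem:density}(2), and $c(\Phi^\Pi)<\infty$ by Proposition~\ref{prop:ftc}. So Proposition~\ref{prop:hopf} applies.

Let $\Phi_1,\Phi_2$ be $P$-invariant realizations, with $\Phi_1$ extreme, and put $c:=c(\Phi_2)/c(\Phi_1)$. Write their dilations over $\mcB$ as $\Phi_j=\iota_j^*\sigma_j\iota_j$, with isometries $\iota_j$ defined on $L^2(\mcB)$. For $f,f'$ with opposite supports, and for vectors $\zeta$ in the space of $\sigma$, set
\[
T\big(\sigma_1(f)\,\iota_1\,\mathsf e\,\sigma(f')\zeta\big):=\sigma_2(f)\,\iota_2\,\mathsf e\,\sigma(f')\zeta .
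\]
By Proposition~\ref{prop:hopf}, $T$ multiplies inner products by $c$. Extended by zero, it is an operator of norm at most $\sqrt c$ which intertwines the actions of $C(Y)$, $H$ and $\mcB$.

Put $\iota:=\iota_2-T\iota_1$ and $\Phi_3:=\iota^*\sigma_2\iota$. The map $\Phi_3$ is equivariant, takes values in $\mcB$, and is dominated by $2\Phi_2+2c\Phi_1$. By Lemma~\ref{lem:mautner} it is $P$-invariant. By construction $\Phi_3(f)\Psi(f')=0$ whenever the supports are opposite, so $\Phi_3=0$ by Lemma~\ref{lem:density}(2). Thus $\iota_2=T\iota_1$ and $\Phi_2\leq c\Phi_1$. Since $\Phi_1$ is extreme, $\Phi_2=\Phi_1$.
\end{proof}

\subsection{Perfectness}
From now on $\Phi:=\Phi^\Pi$. For $\xi=gP\in G/P$ put $\Phi_\xi:=g\Phi$, and let $\xi_0:=P$. We first observe that
\begin{equation}\label{eq:nonopp}
\begin{gathered}
\text{the support of }\Phi_\xi\Phi_\eta\text{ contains opposite pairs}\\
\text{if and only if $\xi$ and $\eta$ are opposite.}
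\end{gathered}
\end{equation}
One direction is Lemma~\ref{lem:density}(2). For the other we may assume that $\xi=\xi_0$ and $\eta=wP$ with $w\neq w_0$. Let $U,V$ be compact and opposite. Then $\Phi(U)^{1/2}\Phi_\eta(V)\Phi(U)^{1/2}$ has finite trace $\Tr_A$ and is fixed by $N\cap wNw^{-1}$. It vanishes by Lemma~\ref{lem:infinite}.

\begin{lemma}\label{lem:panels}
There is a bijection $\alpha\mapsto\alpha'$ of $\Pi$ such that, for $J=\Pi\setminus\{\alpha\}$, the set $I$ of \S~\ref{sec:ftc} is $\Pi\setminus\{\alpha'\}$. On $C(Y_I)$ we have $\Phi=\Phi^J$, and the restriction of $\Phi_\eta$ to $C(Y_I)$ depends only on the $\alpha$-panel of $\eta$.
\end{lemma}

\begin{proof}
The realizations which agree with $\Phi^J$ on $C(Y_I)$ form a compact convex $P$-invariant set. It contains a $P$-fixed point, which must be $\Phi$. So the restriction of $\Phi$ to $C(Y_I)$ is $P_J$-invariant. If $I=\Pi$, then $\Phi_{w_0P}=\Phi_{w_0s_\alpha P}$, contrary to \eqref{eq:nonopp}. As $|I|\geq r-1$, the set $I$ omits exactly one root $\alpha'$.

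Suppose that some $\beta\in\Pi$ is not of the form $\alpha'$. Then the restriction of $\Phi$ to $C(Y_{\{\beta\}})$ is invariant under all the groups $P_{\Pi\setminus\{\alpha\}}$, hence under $G$. Composing it with the trace of $\mcM^G$ contradicts (F2).
\end{proof}

\begin{lemma}\label{lem:gallery}
Let $t\in\CC^n\otimes\mcM$, and let $S(\eta)$ be the support of $\Phi\,t\,\Phi_\eta$. Assume that every $S(\eta)$ is $H$-invariant, and that it contains no opposite pair unless $\eta$ is opposite to $\xi_0$. Then $S(\xi_0)$ is contained in the diagonal.
\end{lemma}

\begin{proof}
Suppose that $S(\eta)$ contains a pair $(y,y')$ of position $w$, and that $\ell(ws_{\alpha'})>\ell(w)$. We claim that $S(\eta')$ contains the pairs of position $ws_{\alpha'}$, for some $\eta'$ in the $\alpha$-panel of $\eta$.

Assume not. The union of the sets $S(\eta')$ over this panel is closed, since $H$ has finitely many orbits. It contains no pair $(y,y'')$ with $y''\neq y'$ in the $\alpha'$-panel of $y'$. Choose $\chi\in C(Y)$ equal to $1$ near $y'$, with support opposite to the closure of a nonempty open set $V$. Let $f\in C(Y)$ and $f_0\in C(Y_{\Pi\setminus\{\alpha'\}})$ be nonnegative bump functions at $y$ and at the panel of $y'$. If their supports are small enough, then $\Phi(f)\,t\,\Phi_{\eta'}(f_0(1-\chi))=0$ for every $\eta'$. By Lemma~\ref{lem:panels},
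\[
x:=\Phi(f)\,t\,\Phi_\eta(f_0)=\Phi(f)\,t\,\Phi_{\eta'}(f_0\chi)\qquad\text{for every }\eta'\text{ in the panel}.
\]
Given $\zeta\in G/P$, choose $\eta'$ not opposite to $\zeta$. Then $x\Phi_\zeta(V)=0$ by \eqref{eq:nonopp}. Lemma~\ref{lem:density}(1) gives $x=0$, contrary to $(y,y')\in S(\eta)$. This proves the claim.

If $S(\xi_0)$ contained a position $w\neq e$, the claim would give a gallery of length less than $\ell(w_0)$ from $\xi_0$ to a chamber $\eta$ such that $S(\eta)$ contains opposite pairs. This is excluded.
\end{proof}

\begin{theorem}\label{thm:perfect}
The realization $\Phi$ is perfect.
\end{theorem}

\begin{proof}
By \eqref{eq:nonopp}, Lemma~\ref{lem:gallery} applies to $t=1$. So $\Phi(U)\Phi(V)=0$ for disjoint compact sets, and by regularity for disjoint Borel sets. Hence every $\Phi(U)$ is a projection.
\end{proof}

\section{Commutation of the Realizations}\label{sec:commute}

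\subsection{Twisted Invariants}
Let $\tau$ be a unitary representation of $P$ on $\CC^n$ which is trivial on $N$. A Borel section $y\mapsto h_y$ of $H\to Y$ gives the cocycle $\tau_h(y):=\tau(h_y^{-1}h\,h_{h^{-1}y})$. We call $t\in\CC^n\otimes\mcM$ \emph{$\tau$-invariant} if
\[
\Phi(\tau_h)\,h(t)=t\qquad(h\in H).
\]
A change of section multiplies such elements by a unitary function of $\Phi$, so it does not affect the next statement.

\begin{proposition}\label{prop:twisted}
Let $J\neq\emptyset$. If $t$ is $\tau$-invariant and fixed by the subgroup $N_J$ of $G$, then $t$ commutes with $\Phi(C(Y))$.
\end{proposition}

\begin{proof}
If $t,t'$ are two such elements, then $t^*t'$ is a scalar by \eqref{eq:HM}. So these elements form a Hilbert space, on which $P<G$ acts unitarily. An orthonormal basis $(t_j)$ consists of isometries with orthogonal ranges. Let $\eta=wP$ with $w\neq w_0$, and put
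\[
\Phi'(f):=\sum_jt_j\,\Phi_\eta(f)\,t_j^* .
\]
This positive contraction does not depend on the basis, so its values are fixed by $P\cap wPw^{-1}$. It is equivariant for the twisted action $h\cdot x:=\Phi(\tau_h)h(x)\Phi(\tau_h)^*$ on $M_n(\mcB)$, where $\mcB=\mcM^{MA}$.

We claim that $\Tr_A(\Phi(V)\Phi'(U))<\infty$ for compact opposite sets $U,V$. Proposition~\ref{prop:hopf} applies to $\mcN=\mcB$, $\sigma=\Phi$ and $\Phi_0=\Phi_{w_0P}$, and we use the notation of its proof. Take for $V$ a compact neighborhood of $y_+$ in $\bar Ny_+$, and choose the section with values in $\bar N$ over this cell. Let $h=h_2bh_1$, where $h_j\in\supp\chi_j$ and $b\in MA^+$. If $\chi_1$ and $\chi_2$ are supported close enough to $e$, then $\|\tau_h-\tau(b)\|\leq\frac18$ on $hV$, uniformly in $b$. Hence
\[
h\cdot(1\otimes x)\geq1\otimes h\big(x-\tfrac14\Phi(V)\big)\qquad\text{for }0\leq x\leq\Phi(V).
\]
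Since $\lambda$ is normal, we can choose such an $x$ of finite trace with $\lambda(x)\geq\frac12\lambda(\Phi(V))>0$. Define $\tilde x_b$ like $x_b$, from $1\otimes x$ and the twisted action. By \eqref{eq:mean},
\[
\mathbb E_b\,\tilde x_b\geq\tfrac14\lambda(\Phi(V))\,\Phi(\chi_2^+).
\]
On the other hand $\Tr_A(\tilde x_b\Phi'(f_0))=\Tr_A((1\otimes x)\Phi'(f_b))$ stays bounded. So $\Tr_A(\Phi(\chi_2^+)\Phi'(f_0))<\infty$, and the claim follows by invariance.

Lemma~\ref{lem:infinite} now gives $\Phi(V)\Phi'(U)\Phi(V)=0$. Thus $\Phi(V)\,t\,\Phi_\eta(U)=0$ for every $t$ in our Hilbert space. Translating by $P$, we get the same for every $\eta$ not opposite to $\xi_0$. The support of $\Phi\,t\,\Phi_\eta$ is $H$-invariant, because $\Phi(\tau_h)$ commutes with $\Phi$. By Lemma~\ref{lem:gallery}, $\Phi\,t\,\Phi$ is supported on the diagonal, which means that $t$ commutes with $\Phi$.
\end{proof}

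\subsection{Adjacent Chambers}

\begin{proposition}\label{prop:adjacent}
If $\xi$ and $\eta$ lie in a common panel, then the ranges of $\Phi_\xi$ and $\Phi_\eta$ commute.
\end{proposition}

\begin{proof}
We may assume that $\xi=\xi_0$ and that the panel has type $\alpha$. Put $J=\Pi\setminus\{\alpha\}$ and $I=\Pi\setminus\{\alpha'\}$. We pass to an ergodic action of a group of rank one. If commutation failed there, we could construct a twisted invariant contradicting Proposition~\ref{prop:twisted}.

\emph{Step 1: reduction to rank one.} Let $\mcC:=\mcM^{N_J}\cap\Phi(C(Y_I))'$. This algebra is invariant under $P_J\times H$, and $\mcC^H=\CC$. By (F4), $\mcC=\Ind_{P_I}^H\mcC_1$. Let $S$ be the quotient of $P_I$ which acts faithfully on $P_I/P$. It is a group of isometries of a symmetric space $S/K_0$ of rank one, it contains the identity component of the isometry group, and it is unimodular. The space $P_I/P=S/Q$ is the boundary of $S/K_0$.

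Let $\mcC_0\subseteq\mcC_1$ be the algebra fixed by the kernel of $P_I\to S$. Then $S$ acts ergodically on $\mcC_0$, and commutes with the action of $P_J<G$. By Lemma~\ref{lem:panels} and Theorem~\ref{thm:perfect}, each $\Phi_\eta$ with $\eta$ in the panel is induced from an $S$-equivariant homomorphism $\phi_\eta:C(S/Q)\to\mcC_0$. It suffices to show that $\phi:=\phi_{\xi_0}$ has central range.

\emph{Step 2: an invariant weight.} By ergodicity, $\omega(x):=\int_Ss(x)\,ds\in[0,\infty]$ defines a faithful normal weight on $\mcC_0$. We check that it is semifinite. Let $m_I$ be the $K_0$-invariant probability measure on $S/Q\subseteq Y$. Its orbit in $\operatorname{Prob}(Y)$ is $Hm_I=H\times_{P_I}S/K_0$. If $h\in\Sigma_R^I$ and $\min_{\beta\in I}\beta(\kappa(h))\to\infty$, then $hm$ approaches a compact subset of this orbit, depending only on $R$. By \eqref{eq:vanish}, the image of $\Theta_J$ under $h\mapsto hm$ is therefore an equivariant operator valued probability measure on $Hm_I$. Its marginal on $Y_I$ is the projection valued measure $\Phi$, so it is $L^\infty(Y_I)$-linear with values in $\mcC$. Hence it is induced from an equivariant measure on $S/K_0$ with values in $\mcC_0$. The values of the latter on balls have finite weight and increase to $1$.

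The weight $\omega$ is invariant under $S\times P_J$, so its modular automorphisms commute with this group. Applied to $\phi$, they induce $P$-invariant realizations. By Theorem~\ref{thm:unique} they fix $\phi$. Thus $\phi$ takes values in the centralizer of $\omega$, and $C(S/Q)$ acts on $L^2(\mcC_0,\omega)$ both on the left and on the right.

\emph{Step 3: the part off the diagonal.} Suppose that $\phi$ is not central. Then the joint spectral measure of these two actions is not carried by the diagonal. Write $Q=N_0B$, where $N_0$ is the unipotent radical, $B=M_0\times A_0$, $M_0$ is compact and $A_0\cong\RR$. The pairs of distinct points of $S/Q$ form the homogeneous space $S/B$. By Mackey's imprimitivity theorem, the corresponding part of $L^2(\mcC_0,\omega)$ consists of the functions
\[
\zeta:S\to\mathcal V,\qquad\zeta(sb)=b^{-1}\zeta(s),
\]
which are square integrable over $S/B$, for some nonzero unitary $B$-module $\mathcal V$. The group $S$ acts by left translation, and $\phi(f)$ acts on the left as multiplication by $f(sQ)$.

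Choose a Borel section $y\mapsto k_y\in K_0$ over $S/Q$. In the coordinates $k_ynb$, Haar measure is $dy\,dn\,db$, and we give $dy$ and $M_0$ mass one. The vectors $\zeta$ for which $x\mapsto\langle x,\zeta\rangle$ extends to a normal functional $\omega_\zeta$ on $\mcC_0$ are dense in $L^2(\mcC_0,\omega)$. Cut such vectors on the left and on the right by disjoint compact subsets of $S/Q$. We obtain a $\zeta$ with compact support in $S/B$, such that $\omega_\zeta$ is normal, vanishes on the commutant of $\phi$, and
\[
\zeta_0:=\iint\zeta(k_yn)\,dy\,dn\neq0 .
\]

Let $B_\ell:=M_0\times[0,\ell]$. There are an irreducible unitary representation $\tau$ of $B$, on some $\CC^d$, and a unit vector $\mathbf e\in\CC^d$, such that
\begin{equation}\label{eq:fejer}
\liminf_{\ell\to\infty}\ \ell^{-1/2}\Big\|\int_{B_\ell}\overline{\tau(b)^{-1}\mathbf e}\otimes b\zeta_0\,db\Big\|>0 .
\end{equation}
Indeed, by the Peter--Weyl theorem we can choose $\tau|_{M_0}$ and $\mathbf e$ so that the integral over $M_0$ is a nonzero vector. The square of the expression in \eqref{eq:fejer} is then a Fej\'er mean of the spectral measure of this vector for $A_0$. We choose the character $\tau|_{A_0}$ at a point where that measure has positive lower density. Extend $\tau$ to $Q$, trivially on $N_0$.

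\emph{Step 4: a twisted invariant.} Define a unit vector $F\in L^2(S;\CC^d)$ by
\[
F(k_ynb):=\varphi(n)\,\ell^{-1/2}\,\one_{B_\ell}(b)\,\tau(b)^{-1}\mathbf e ,
\]
where $\varphi$ is the normalized indicator function of a F\o lner set in $N_0$. Let $\ell\to\infty$, and for each $\ell$ take the F\o lner set sufficiently invariant. Then, uniformly on compact sets,
\begin{equation}\label{eq:folner}
\ell^{1/2}\|F(\cdot\,n)-F\|_2\to0\quad(n\in N_0),\qquad\|F(\cdot\,q)-\tau(q)^{-1}F\|_2\to0\quad(q\in Q).
\end{equation}
For $x\in\mcC_0$ with $\omega(x^*x)\leq1$, put
\[
t(x):=\int_S\phi\big(y\mapsto F(s^{-1}k_y)\big)\,s(x)\,ds\ \in\ \CC^d\otimes\mcC_0 .
\]
Since $\int s(x^*x)\,ds\leq1$, the Cauchy--Schwarz inequality gives $\|t(x)\|\leq1$. Applying $s_0\in S$ to $t(x)$ replaces $F(s^{-1}k_y)$ by $F(s^{-1}k_yq)$, where $q=k_y^{-1}s_0k_{s_0^{-1}y}$ stays in a compact subset of $Q$. By \eqref{eq:folner} and the same inequality, every weak limit $t$ of such elements, as $\ell\to\infty$, satisfies
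\[
\phi\big(y\mapsto\tau(k_y^{-1}s_0k_{s_0^{-1}y})\big)\,s_0(t)=t\qquad(s_0\in S).
\]

A change of variables gives $\omega_\zeta(t(x))=\langle x,\zeta'\rangle$, coordinate by coordinate, where
\[
\zeta'(g)=\iiint\overline{F(gb^{-1}n^{-1})}\otimes b^{-1}\zeta(k_yn)\,dy\,dn\,db .
\]
Here $n$ ranges over a compact set. By \eqref{eq:folner} we may omit $n^{-1}$, with an error tending to $0$ in $L^2(S/B)$. The resulting function takes at $k_yn$ the value
\[
\varphi(n)\,\ell^{-1/2}\int_{B_\ell}\overline{\tau(b)^{-1}\mathbf e}\otimes b\zeta_0\,db .
\]
So $\liminf\|\zeta'\|>0$ by \eqref{eq:fejer}. For each $\ell$ we can thus choose $x$ so that $\omega_\zeta(t(x))$ stays away from $0$. A weak limit $t$ then has $\omega_\zeta(t)\neq0$, and so it does not commute with $\phi$. Inducing from $P_I$ to $H$, we get a $\tau$-invariant element of $\CC^d\otimes\mcC$ which does not commute with $\Phi$. This contradicts Proposition~\ref{prop:twisted}.
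\end{proof}

\subsection{Arbitrary Chambers}

\begin{theorem}\label{thm:commute}
The ranges of all the $\Phi_\xi$, $\xi\in G/P$, commute.
\end{theorem}

\begin{proof}
We show that if $\xi,\eta_1,\eta_2$ lie in one apartment, and $\Phi_{\eta_1}$ and $\Phi_{\eta_2}$ both commute with $\Phi_\xi$, then they commute with each other. The theorem then follows from Proposition~\ref{prop:adjacent}, by induction on the length of a minimal gallery.

We may assume that the apartment is the one fixed by $A$. Let $\bar\xi$ be its chamber opposite to $\xi$. By Proposition~\ref{prop:ftc}, the elements $\Phi_\xi(f)\Phi_{\bar\xi}(f')$, where $f$ and $f'$ have opposite supports, lie in $L^2(\mcM^A)$. Let $\mcK$ be their closed span. Its left support is a nonzero $H$-invariant projection of $\mcM^A$, so it equals $1$.

Let $\eta$ be a chamber of the apartment such that $\Phi_\eta$ commutes with $\Phi_\xi$. Choose a minimal gallery from $\xi$ to $\bar\xi$, of type $(\alpha_1,\dots,\alpha_n)$ with $n=\ell(w_0)$, which reaches $\eta$ after $k$ steps. The support of $\Phi_\xi\Phi_\xi$ is the diagonal. Applying Lemma~\ref{lem:panels} repeatedly, we see that every pair in the support of $\Phi_\xi\Phi_\eta$ is joined by a gallery of type $(\alpha_1',\dots,\alpha_k')$, possibly with repetitions. The same holds for $\Phi_\eta\Phi_{\bar\xi}$ and $(\alpha'_{k+1},\dots,\alpha_n')$.

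On $L^2(\mcM^A)$, the left actions of $\Phi_\xi$ and $\Phi_\eta$ and the right action of $\Phi_{\bar\xi}$ commute. For a vector in $\mcK$, their joint spectral measure is carried by triples $(y,y',\bar y)$ in which $y$ and $\bar y$ are opposite and $y'$ is the $k$-th chamber of a gallery of type $(\alpha_1',\dots,\alpha'_n)$ between them. Such a gallery is minimal, so $y'$ is a continuous function of $(y,\bar y)$. Hence $\Phi_\eta$ preserves $\mcK$, and acts on it by functions of the left action of $\Phi_\xi$ and the right action of $\Phi_{\bar\xi}$. The commutators of $\Phi_{\eta_1}$ with $\Phi_{\eta_2}$ therefore annihilate $\mcK$, and so they vanish.
\end{proof}

\section{Rigidity of Couplings}\label{sec:rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:monotony}]
For ergodic couplings this is Theorems~\ref{thm:unique}, \ref{thm:perfect} and \ref{thm:commute}. By Corollary~\ref{cor:reduction} and disintegration, it also holds for the subalgebra of $\mcM$ induced from $\mcF'\cap\mcM_0$. Let $\Phi$ be the $P$-invariant realization in this subalgebra, and let $\mathcal E$ be the trace preserving conditional expectation onto it. If $\Phi'$ is any $P$-invariant realization in $\mcM$, then $\mathcal E\circ\Phi'=\Phi$. By the Schwarz inequality,
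\[
\mathcal E\big(|\Phi'(f)-\Phi(f)|^2\big)\leq\Phi(|f|^2)-|\Phi(f)|^2=0 .
\]
Since $\mathcal E$ is faithful, $\Phi'=\Phi$.
\end{proof}

\begin{lemma}\label{lem:proper}
Let $\mcZ\subseteq\mcM$ be the abelian von Neumann algebra generated by the ranges of all the $\Phi_\xi$. It contains a partition of unity for $H$. It also contains an element $z'\geq0$ with support $1$ such that $\int_Gg(z')\,dg\leq1$.
\end{lemma}

\begin{proof}
Let $(\xi_n)$ be dense in $G/P$. The homomorphisms $\Phi_{\xi_n}$ define an $H$-equivariant map from the measure space underlying $\mcZ$ to $Y^{\mathbb N}$. By Lemma~\ref{lem:density}(1), almost every value is a dense sequence in $Y$. The stabilizers of its initial segments form a decreasing chain of algebraic subgroups with trivial intersection, so one of them is trivial. The $H$-orbits in $Y^n$ are locally closed \cite[\S3.1]{Zim}. Hence the action of $H$ is free and has a measurable cross section, which gives a partition of unity $z\in\mcZ$.

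By \eqref{eq:trB}, $\Tr z<\infty$. So the $G$-invariant function $\int_Gg(z)\,dg$ is integrable for $\Tr_G$, and in particular finite almost everywhere. Put $z_1:=z\,(1+\int_Gg(z)\,dg)^{-1}$ and $z':=\sum_{n\geq1}2^{-n}h_n(z_1)$, where $(h_n)$ is dense in $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x,y\in\mcP$ be partitions of unity for $\Gamma$ and $\Lambda$. Let $\Lambda$ act diagonally on tensor products. With the trace $\Tr_\Lambda$, the algebra $(\mcP\ovt\mcP)^\Lambda$ is a coupling of $\Gamma$ with itself: the elements $\sum_{s\in\Lambda}s(x\otimes y)$ and $\sum_{s\in\Lambda}s(y\otimes x)$ are partitions of unity of finite trace. The same holds for $(\mcP^\Gamma\ovt\mcP\ovt\mcP)^\Lambda$, since $\mcP^\Gamma$ has a finite $\Lambda$-invariant trace.

Put $\tilde\mcP:=\Ind_\Gamma^G\mcP$. We apply Theorem~\ref{thm:monotony} to $\mcM=(\tilde\mcP\ovt\tilde\mcP)^\Lambda$, with $H$ acting on the first factor and $G$ on the second. We obtain a realization $\Phi$ and an abelian algebra $\mcZ$. Three copies $H_1,H_2,G$ of our group act on $\mcM^{(3)}:=(\tilde\mcP\ovt\tilde\mcP\ovt\tilde\mcP)^\Lambda$. Let $\Phi^{13},\mcZ^{13}$ and $\Phi^{23},\mcZ^{23}$ be the copies of $\Phi,\mcZ$ in the indicated factors.

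We claim that $\mcZ^{13}$ commutes with $\mcZ^{23}$. Consider the $H_2$-equivariant unital positive maps
\[
C(Y)\longrightarrow(\mcM^{(3)})^{H_1}\cap(\mcZ^{13})' .
\]
They form a compact convex $G$-invariant set. To see that it is nonempty, average $\Phi^{23}$ under conjugation by the unitary group of $\mcZ^{13}$, which is abelian and fixed by $H_2$. This gives an $H_2$-equivariant map $\Psi$ commuting with $\mcZ^{13}$. If $z\in\mcZ^{13}$ is a partition of unity for $H_1$, then $f\mapsto\int_{H_1}h(z\Psi(f))\,dh$ belongs to our set. So the set contains a $P$-fixed point. The algebra $(\mcM^{(3)})^{H_1}$ is induced from $(\mcP^\Gamma\ovt\mcP\ovt\mcP)^\Lambda$, so by Theorem~\ref{thm:monotony} this fixed point is $\Phi^{23}$. The claim follows by $G$-invariance.

By the claim, the slices $(\omega\otimes\mathrm{id})(z)$, with $z\in\mcZ$ and $\omega$ a normal functional, commute with each other. They generate a $G\times\Lambda$-invariant abelian algebra $\mcZ_1\subseteq\tilde\mcP$. Slice the element $z'$ of Lemma~\ref{lem:proper} by a faithful normal state. The result has support $1$, and it has finite trace by \eqref{eq:trB}. So the trace is semifinite on $\mcZ_1$. By (F4), the algebra generated by $\mcZ_1$ and the central subalgebra $L^\infty(G/\Gamma)$ is induced from a subalgebra $L^\infty(\Omega)\subseteq\mcP$. This subalgebra is as required in (1).

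The trace preserving conditional expectation onto $L^\infty(\Omega)$ carries $x$ and $y$ to integrable partitions of unity. Multiply $\Omega$ by an essentially free probability measure preserving action of $\Gamma\times\Lambda$. On the product, each of the two groups acts freely and has an integrable partition of unity, hence a fundamental domain of finite measure. So $\Gamma$ and $\Lambda$ are measure equivalent. By Furman's theorem \cite[Theorem~3.1]{Fur}, every countable group measure equivalent to $\Gamma$ maps with finite kernel onto a lattice in $\Aut(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cor}]
(1) Lattices in the same group are measure equivalent. The converse follows from Theorem~\ref{thm:main} and the Mostow--Margulis rigidity theorem.

(2) This uses a construction from \cite{IPR}. Identify the two crossed products, and let $\mcB=\mcB_1=\mcB_2$. On the basic construction of $\mcB\subseteq\mcB\rtimes\Gamma$, the group $\Gamma$ acts by conjugation with left multiplications, and $\Lambda$ by conjugation with right multiplications. These actions commute and preserve the trace, and the Jones projection is a fundamental domain for both. So Theorem~\ref{thm:main} applies.
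\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:robust}}\label{app}

Choose $\beta\in\Pi$ adjacent to $\alpha$ in the Dynkin diagram, and a homomorphism $\mathrm{SL}_2(\RR)\to L$ associated with $\beta$. Let $L_0$ be a countable dense subgroup of $L$ containing the image of $\mathrm{SL}_2(\mathbb Q)$. A nonzero vector $Z_0$ in $\mathfrak g_{-\alpha}$ or in $\mathfrak g_\alpha$ is an extreme weight vector for $\mathrm{SL}_2(\RR)$, of nonzero weight. So there is an equivariant homogeneous polynomial map $Z:\RR^2\to\mathfrak g$ of positive degree whose image contains $Z_0$. The set $\exp Z(\RR^2)$ generates a connected unipotent group $N'$. Conjugation by $A_{\{\alpha\}}$ preserves $N'$ and multiplies all the vectors $Z(w)$ by the same positive scalar.

Let $\lambda$ be the left regular representation of $G$. For $\varphi\in C_c^\infty(\RR^2\setminus\{0\})$ put
\[
S_t(\varphi):=\int\varphi(w)\,\lambda(\exp Z(tw))\,dw ,
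\]
and, if $\int\varphi=0$,
\[
S(\varphi):=\lim_{\varepsilon\to0}\int_\varepsilon^1S_t(\varphi)\,\frac{dt}t .
\]
This is a singular integral of the kind studied in \cite{RS}. We recall why it converges strongly on $L^2(G)$. The input is the following fact (\cite[\S2]{RS}, \cite[\S7]{CNSW}): a polynomial map which is a submersion somewhere carries smooth compactly supported densities to $L^1$ functions satisfying an $L^1$ H\"older condition.

For large $k$, the map taking $2^k$ points $w_j$ to the alternating product of the $\exp(\mp Z(w_j))$ is a submersion onto $N'$ somewhere, because these elements generate $N'$. So $(S_1^*S_1)^{2^{k-1}}$ is convolution by an $L^1$ H\"older function on $N'$. Since $\int\varphi=0$, we get $\|(S_1^*S_1)^{2^{k-1}}S_t^*\|=O(t^\epsilon)$ for $t\leq1$ and some $\epsilon>0$. Now use the inequality
\[
\|BC\|^{2^k}\leq\|C\|^{2^k-1}\|(B^*B)^{2^{k-1}}C\|
\]
and conjugate by $A_{\{\alpha\}}$. We find that $\|S_tS_{t'}^*\|$, and in the same way $\|S_t^*S_{t'}\|$, is $O(\min(t/t',t'/t)^{\epsilon'})$ with $\epsilon'>0$. By the Cotlar--Stein lemma the truncated integrals are uniformly bounded, and they converge on smooth vectors. By the Banach--Steinhaus theorem, $\|S(\varphi)\|$ is a continuous seminorm in $\varphi$.

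The operator $S(\varphi)$ is left convolution by a compactly supported distribution. So it applies to the bounded maps $h_n$, and the functions
\[
F_n^\varphi(g):=\big\langle(S(\varphi)h_n)(g),h_n(g)\big\rangle
\]
are bounded in $L^2(Cg_0)$ for every compact set $C$, uniformly in $n$ and $g_0$. Let $F^\varphi$ be their weak limit in $L^2_{\mathrm{loc}}$ along a fixed ultrafilter.

The operator $S(\varphi)$ commutes with right translations and with the $\sigma_{n,\gamma}$. Moreover $\sigma_{n,\gamma}^*\sigma_{n,\gamma}h_n-h_n\to0$, because $\sigma_{n,\gamma}$ asymptotically preserves the norm of $h_n$. So the first hypothesis shows that $F^\varphi$ is right $\Gamma$-invariant, and by the uniform local bound it lies in $L^2(G/\Gamma)$. For $l\in\mathrm{SL}_2(\RR)$ we have $\lambda(l)S(\varphi)\lambda(l)^{-1}=S(l\varphi)$. So the second hypothesis shows that the continuous functional
\[
\mathcal I(\varphi):=\int_{G/\Gamma}F^\varphi
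\]
is invariant under $\mathrm{SL}_2(\mathbb Q)$, and hence under $\mathrm{SL}_2(\RR)$.

Extend $\mathcal I$ to a distribution $\tilde{\mathcal I}$ on $\RR^2\setminus\{0\}$. Then $l\tilde{\mathcal I}-\tilde{\mathcal I}=c(l)\,dw$ for a homomorphism $c:\mathrm{SL}_2(\RR)\to\CC$, which must vanish. As $\mathrm{SL}_2(\RR)$ is transitive on $\RR^2\setminus\{0\}$, the distribution $\tilde{\mathcal I}$ is a multiple of $dw$. Hence $\mathcal I=0$.

Now take $\varphi=\varphi_0-\frac14\varphi_0(\cdot/2)$, where $\varphi_0\geq0$ has integral one. Then $S(\varphi)=\int_1^2(1-S_t(\varphi_0))\,dt/t$, and so
\[
\operatorname{Re}F_n^\varphi(g)=\frac12\int_1^2\!\!\int\varphi_0(w)\,\big\|h_n(\exp(-Z(tw))g)-h_n(g)\big\|^2\,dw\,\frac{dt}t .
\]
Since $\mathcal I(\varphi)=0$, these nonnegative functions tend to $0$ in $L^1_{\mathrm{loc}}$ along the ultrafilter. Let $\varphi_0$ run through a countable family whose open supports cover $\RR^2\setminus\{0\}$, let $Z_0$ run through bases of $\mathfrak g_{\pm\alpha}$, and pass to a subsequence. Then the Borel subgroup
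\[
G_0:=\{g\in G:\ h_n(g\,\cdot\,)-h_n\to0\text{ locally in measure}\}
\]
contains $\exp Z(w)$ for almost every $w$. By Steinhaus' theorem it contains $\exp(\RR Z(w))$ for almost every $w$, and it also contains $L_0$. The generators of the one-parameter subgroups of $G_0$ thus span an $L$-invariant subspace containing $\mathfrak g_{\pm\alpha}$. The subalgebra which they generate is a nonzero ideal of $\mathfrak g$, so $G_0=G$. The lemma follows by dominated convergence. \qed

\end{document}
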